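\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\supp}{supp}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{corol}[lemma]{Corollary}
\newtheorem{defin}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title[Point charges and discontinuous data]{The mean-field limit of planar point charges\\ with discontinuous data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the two-dimensional Vlasov--Poisson system from Newton's equations, with no cutoff and no noise, for a class of discontinuous initial densities that contains the waterbags. The result holds for both signs of the force and on every bounded time interval. Each particle stays close to its own characteristic, and the empirical measure converges at the optimal rate in Wasserstein distance.
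\end{abstract}

\maketitle

\section{Introduction}

\subsection{General overview}
The Vlasov--Poisson system is expected to describe many point charges, or point masses, whose initial states are drawn independently. For Lipschitz forces, the corresponding mean-field limit goes back to Braun and Hepp \cite{BH} and Dobrushin \cite{Dob}. Hauray and Jabin \cite{HJ} reached singularities $|x|^{-\alpha}$ with $\alpha<1$ by integrating the force across close encounters. The Coulomb force was treated in dimension one by Hauray \cite{Hau}, and for monokinetic data by Duerinckx and Serfaty \cite{Ser}.

One line of work compares particles with characteristics after truncating the force at an $N$-dependent distance, see \cite{Laz,LP,Gra,FP3} and, for the plane, \cite{FP2}. A basic device there, due to Lazarovici and Pickl \cite{Laz,LP}, is to weight positions by $\sqrt{\log N}$ relative to velocities. Iacobelli \cite{Iac} showed that a weight depending on the distance being estimated gives the same square-root gain in Loeper's stability estimate \cite{Loe} for solutions with bounded density.

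The truncation was removed only recently. Extending the duality method of \cite{BDJ}, Duerinckx and Jabin \cite{DJ1} derived the planar system, for both signs, when the limiting solution is sufficiently regular. In \cite{DJ2} they identified the limit of the likelihood ratio, for smooth positive solutions and short times. In three dimensions, He and Lin \cite{HL1,HL2} proved the mean-field limit for $C_c^\infty$ data on a short time interval.

These results do not cover densities with jumps. The simplest example is the \emph{waterbag}, a multiple of the indicator function of a region of phase space. It is a standard initial condition for charged beams and for the study of violent relaxation \cite{Lev}, and the limiting equation is globally well-posed for it. However, the arguments of \cite{BDJ,DJ1,DJ2} are built on $\nabla_v\log f$, which is not a function in this case. The purpose of this work is to prove the planar mean-field limit for such data.

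\subsection{Definitions and main results}
Fix $\sigma\in\{-1,1\}$ and let $K(x)=\sigma x/|x|^2$ on $\R^2$. We write $z=(x,v)$ and consider
\begin{equation}\label{eq:newton}
\dot x_i=v_i,\qquad \dot v_i=\frac1N\sum_{j\ne i}K(x_i-x_j),\qquad z_i(0)=z_i^0,
\end{equation}
where $z_1^0,\dots,z_N^0$ are independent with density $f_0$. The limiting system is
\begin{equation}\label{eq:vp}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad E=K*\rho,\qquad \rho=\int f\,dv.
\end{equation}

\begin{defin}
A Borel probability density $f_0$ on $\R^4$ is \emph{admissible} if it is bounded, has compact support, and for some $C$ satisfies
\begin{equation}\label{eq:H}
\int\osc_rf_0\,dz\le Cr\quad\text{for }0<r\le1,\qquad \osc_rf_0(z):=\sup_{B(z,r)}f_0-\inf_{B(z,r)}f_0 .
\end{equation}
\end{defin}

For instance, $|\Omega|^{-1}\one_\Omega$ is admissible for every bounded Lipschitz domain $\Omega\subset\R^4$. So is every probability density that is a finite sum of Lipschitz functions multiplied by such indicators.

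For bounded and compactly supported data, \eqref{eq:vp} has a unique global solution that is bounded and compactly supported on each interval $[0,T]$, see \cite{UO,Loe}. Its field is bounded and log-Lipschitz in $x$, and $f_t=f_0\circ\Phi_t^{-1}$, where $\Phi_t$ is the measure-preserving flow of $(v,E)$. We denote by $\bar z_i(t)=\Phi_t(z_i^0)$ the characteristics.

\begin{theorem}\label{thm:main}
Let $f_0$ be admissible and let $T,\zeta>0$. There exists $C>0$ such that, with probability at least $1-CN^{-2}$, the system \eqref{eq:newton} has no collision on $[0,T]$ and
$$
\max_{i}\sup_{t\le T}|z_i(t)-\bar z_i(t)|\le N^{-1/3},\qquad
\frac1N\sum_i\sup_{t\le T}|x_i(t)-\bar x_i(t)|^2\le N^{-1+\zeta}.
$$
\end{theorem}

Let $W_1$ be the $1$-Wasserstein distance on $\R^4$, and set $\mu_N(t)=\frac1N\sum_i\delta_{z_i(t)}$.

\begin{corol}\label{cor}
Under the same assumptions, with probability at least $1-CN^{-2}$,
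$$
\sup_{t\le T}W_1(\mu_N(t),f_t)\le CN^{-1/4}.
$$
\end{corol}

\begin{remark}
The rate $N^{-1/4}$ is optimal: every measure with $N$ atoms is at distance at least $cN^{-1/4}$ from a given bounded density on $\R^4$. We do not claim that the exponent $1/3$ is optimal.
\end{remark}

Let us explain the strategy. An encounter at relative speed $u$ and minimal distance $e^{-D}$ changes the velocities by $O(1/(Nu))$, \emph{independently of the depth $D$}, as long as $D\ll Nu^2$. Hence it is enough to exclude depths of the order of a suitable power of $N$. Liouville's theorem alone only excludes depths of order $N$. We do better by running a regularized dynamics backwards from the true configuration. If this brings most particles back within $\e$ of their initial states, then \eqref{eq:H} shows that the volume lost is only about $e^{N\e}$, and depths $D\gg N\e$ are excluded. The argument closes for $\e=N^{-0.69}$, well below the scale of the fluctuations.

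Section~\ref{sec:enc} describes the geometry of encounters, Section~\ref{sec:stab} contains the stability estimates, and Section~\ref{sec:proof} the volume argument. We end with some comments on the scope of the method.

\section{Characteristics and encounters}\label{sec:enc}

Throughout, $N$ is large, $L=\log N$, and $\eta>0$ is small and fixed. We write $X\lesssim Y$ if $X\le CY$ with $C$ independent of $N$. We write $X\preceq Y$ if $X\le N^{C\eta}Y$ for large $N$, with $C$ an \emph{absolute} constant. Finitely many such constants occur, and we take $\eta$ so small that each $C\eta$ is less than $10^{-4}$. The scales are
\begin{gather*}
\e=N^{-0.69},\quad \kappa=N^{-1/2+\eta},\quad \omega=N^{-0.344},\quad \bar\omega=N^{301\eta}\omega,\quad \Lambda=N^{0.311},\\
u_1=N^{-0.3},\quad R=N^{-0.255},\quad u_2=N^{-1/6},\quad r_*=N^{-20}.
\end{gather*}
Here $\e,\kappa,\omega$ will be three accuracies, and $\Lambda$ the maximal depth. We note that
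\begin{equation}\label{eq:num}
\frac{\Lambda}{N\omega^2}=N^{-0.001},\qquad \Lambda\omega=N^{-0.033},\qquad \beta_0:=\frac{\Lambda\omega}{NR^2}=N^{-0.523}.
\end{equation}
Finally, $K_a(x):=\sigma x/\max(|x|,a)^2$.

\subsection{Separation of characteristics}
We divide $[0,T]$ into $\lceil L\rceil$ equal closed intervals, called \emph{windows}. For a window $J$, we let $J^+$ be the union of $J$ and its neighbors.

\begin{lemma}\label{lem:sep}
There exists $M=N^{o(1)}$, $M\ge1$, with the following properties. Let $z,z'\in\supp f_0$, let $d=|z-z'|$, and let $\bar y(t)$ be the difference of the positions of $\Phi_t(z)$ and $\Phi_t(z')$. Then, on $[0,T]$,
\begin{equation}\label{eq:sep}
M^{-1}(d+N^{-1})\le|\bar y|+|\bar y'|+N^{-1}\le M(d+N^{-1}).
\end{equation}
Suppose that $d\ge\omega$ and that $|\bar y(s)|\le d/(ML)$ for some $s\in J$. Then $U=\bar y'(s)$ and $u=|U|$ satisfy $d/(2M)\le u\le2Md$, and $|\bar y'-U|\lesssim u/L$ on $J^+$.
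\end{lemma}

In the latter case we say that the pair \emph{meets in $J$ at speed $u$}.

\begin{proof}
Since $E$ is log-Lipschitz, $|\bar y''|\lesssim L(|\bar y|+N^{-1})$. As in \cite{LP,Iac}, we give more weight to positions: the quantity $Q=\sqrt L(|\bar y|+N^{-1})+|\bar y'|$ satisfies $|Q'|\lesssim\sqrt L\,Q$. This gives \eqref{eq:sep} with $M=e^{C\sqrt L}$, and the bounds on $u$ follow. Moreover $Q(s)\lesssim u$, so $Q\lesssim u$ on $J^+$. As $|\bar y(s)|\le 2u/L$, we get $|\bar y|\lesssim u/L$, and then $|\bar y''|\lesssim u$, on $J^+$.
\end{proof}

\subsection{Three classes of particles}
As in \cite{Gra,FP3}, we sort the particles according to the encounters of their characteristics. Let $d_{ij}=|z_i^0-z_j^0|$. By \emph{components} we mean the connected components of the graph $\{d_{ij}\le R\}$. We assume for now that they have at most $150$ elements, see Lemma~\ref{lem:typ}. We call $i,j$ \emph{linked} if $d_{ij}\le u_2$ and $\min_{[0,T]}|\bar x_i-\bar x_j|\le\bar\omega$.
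\begin{itemize}
\item $A$ is the union of the components that contain a pair with $d_{ij}\le\bar\omega$.
\item $B\supset A$ is the union of the components that contain a pair with $d_{ij}\le u_1$, or a particle linked to an element of $A$.
\item The particles outside $B$ are called \emph{regular}.
\end{itemize}

We also need a partition into \emph{groups}. For a set $G$ of indices let $\ell_G=\omega N^{2\eta(|G|-1)}$. Starting from singletons, we merge $G$ and $G'$ whenever $d_{ij}\le N^\eta\max(\ell_G,\ell_{G'})$ for some $i\in G$, $j\in G'$, until this is no longer possible. By induction, each group lies in a component and its initial states have diameter at most $\ell_G\le N^{-3\eta}\bar\omega$. The particles outside $A$ remain singletons. For $i\in G$ we set
$$
\ell_i=\ell_G,\qquad \tau_i=\ell_i\ \text{ if }i\in A,\qquad \tau_i=\kappa\ \text{ if }i\notin A.
$$
Two particles in different groups are called \emph{separated}. They satisfy $d_{ij}\ge N^\eta\ell_{ij}$, where $\ell_{ij}=\max(\ell_i,\ell_j)$.

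\begin{defin}
A trajectory $z_i=(x_i,\dot x_i)$, defined on an interval $I\subset[0,T]$, is \emph{tame} if $|z_i-\bar z_i|\le N^{\eta/2}\ell_i$ and $|x_i-\bar x_i|\le N^{\eta/2}\tau_i$ on $I$.
\end{defin}

\subsection{The impulse of an encounter}
Let $y$ be the relative position of two tame trajectories of a separated pair. If the pair does not meet in $J$, then $|y|\ge d_{ij}/(2ML)$ on $I\cap J$. If it does, then $y'=U+o(u)$ on $I\cap J^+$. Hence, if $t_*$ minimizes $|y|$ on a closed subinterval of $I\cap J^+$, on that subinterval we have
\begin{equation}\label{eq:line}
|y(t)|\asymp|y(t_*)|+u|t-t_*|.
\end{equation}
Summing over the windows, we find
\begin{equation}\label{eq:abs}
\int_I\frac{dt}{\max(|y|,a)}\preceq\frac{1+|\log a|}{d_{ij}}\qquad\text{for }0<a\le1.
\end{equation}
With the notation of Lemma~\ref{lem:sep}, define
$$
h_\tau(y)=\frac{\tau}{|y|^2+\tau^2}+\frac L\tau\one_{|y|\le4\tau},\qquad
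w_\tau(z,z')=\int_0^T\frac{\tau\,dt}{|\bar y|^2+\tau^2}.
$$
We let $w_{ij}=w_\omega(z_i^0,z_j^0)$ if $i$ or $j$ is in $A$, and $w_{ij}=w_\kappa(z_i^0,z_j^0)$ otherwise.

\begin{lemma}\label{lem:pair}
Let $i,j$ be separated. Let $y$ and $\hat y$ be relative positions of tame trajectories of $i$ and $j$, defined on $I$ and on $[0,T]$ respectively.

\emph{(i)} Suppose that $r_*\le a,a'\le\tau\le N^{2\eta/3}\ell_{ij}$ and that $|y-\hat y|\le2\tau$ on $I\cap J$. Then
\begin{equation}\label{eq:pair}
\int_{I\cap J}|K_a(y)-K_{a'}(\hat y)|\,dt\lesssim\int_{J^+}h_\tau(\hat y)\,dt.
\end{equation}
If $|y|\le\tau$ somewhere in $I\cap J$, then the pair meets in $J$ and $1/u$ obeys the same bound.

\emph{(ii)} For $r_*\le a,a'\le\kappa$ we have $\int_I|K_a(y)-K_{a'}(\hat y)|\,dt\preceq w_{ij}$. If $|y|\le\kappa$ somewhere in $I$, then $1/d_{ij}\preceq w_{ij}$.
\end{lemma}

\begin{proof}
We have $|K_\tau(y)-K_\tau(\hat y)|\lesssim\tau/(|\hat y|^2+\tau^2)$ and $|K_a(y)-K_\tau(y)|\le\one_{|y|<\tau}/\max(|y|,r_*)$. The latter term, and its analogue for $\hat y$, vanish unless $|\hat y(s)|\le3\tau$ for some $s\in J$. In that case the pair meets in $J$, and by \eqref{eq:line} both terms have integral $\lesssim L/u$. Also, $|\hat y|\le4\tau$ on a subinterval of $J^+$ of length $\tau/(2u)$, so $L/u\lesssim\int_{J^+}h_\tau(\hat y)$. This proves (i). For (ii), take $\tau=2N^{\eta/2}\max(\tau_i,\tau_j)$ and note that $\int_0^Th_\tau(\hat y)\preceq w_{ij}$.
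\end{proof}

We will sum \eqref{eq:pair} as follows. Let $r_*\le\tau\le1$, and suppose that at most $N$ curves $\hat y_j$ satisfy $\int_J\#\{j:|\hat y_j|\le r\}\,dt\lesssim Nr^2|J|$ for all $r\ge\tau$ and all windows. Then a dyadic decomposition gives
\begin{equation}\label{eq:sum}
\frac1N\sum_j\int_{J^+}h_\tau(\hat y_j)\,dt\lesssim L\tau|J|.
\end{equation}

\subsection{Typical configurations}
Set $\delta=N^\eta\e$ and
$$
\theta_r(z)=\log^+\frac{f_0(z)}{\inf_{B(z,r)}f_0+\delta}.
$$

\begin{lemma}\label{lem:typ}
With probability $1-O(N^{-2})$ the initial configuration is \emph{typical}, in the following sense. In \emph{(c)} and \emph{(d)} the sums are restricted to $j$ separated from $i$.
\begin{itemize}
\item[(a)] Components have at most $150$ elements, and $|x_i^0-x_j^0|>r_*$ for $i\neq j$.
\item[(b)] We have $|A|\preceq N^{0.624}$. For $t\le T$, $r\ge\kappa$, and $x$ in a fixed large ball,
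\begin{gather*}
\#\{j:|\bar x_j(t)-x|\le r\}\lesssim Nr^2,\qquad \#\{j\in A:|\bar x_j(t)-x|\le\bar\omega\}\preceq1,\\
\Big|\frac1N\sum_jK_\kappa(x-\bar x_j(t))-E(t,x)\Big|\lesssim\kappa.
\end{gather*}
\item[(c)] For all $i$, $\sum_jw_{ij}/d_{ij}\preceq\omega^{-2}$ and $\sum_{j\in A}w_{ij}\preceq\omega^{-1}$. For $i\notin A$, also $\sum_{j\in A}w_{ij}/d_{ij}\preceq R^{-2}$.
\item[(d)] For all regular $i$,
$$
\sum_{j\in A}w_{ij}\Big(1+\frac{\Lambda\omega}{d_{ij}}\one_{d_{ij}\ge u_2}\Big)+\sum_{j\in B\setminus A}w_{ij}\Big(1+\frac{\Lambda\beta_0}{d_{ij}}\Big)\preceq N^{0.301}.
$$
\item[(e)] $\sum_{i\in A}\theta_{\bar\omega}(z_i^0)+\sum_{i\in B}\theta_{N^\eta\kappa}(z_i^0)\preceq N^{0.3}$.
\end{itemize}
\end{lemma}

\begin{proof}
The expected number of trees on $151$ vertices in the graph $\{d_{ij}\le R\}$ is $\lesssim N(NR^4)^{150}=N^{-2}$. The second part of (a) fails with probability $\lesssim N^2r_*^2$. All the other bounds will hold outside events of probability smaller than any power of $N$. We may therefore take unions over $i$, over dyadic $r$, and over a net of mesh $N^{-2}$ in $(t,x)$.

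The first and third displayed bounds in (b) follow from Bernstein's inequality. Indeed $N\kappa^2=N^{2\eta}$, the variable $K_\kappa(x-\bar x_j)$ is bounded by $1/\kappa$ and has variance $\lesssim L$, and $|K_\kappa*\rho-E|\lesssim\kappa$.

\smallskip\noindent\emph{Counting paths.} We use the moment method for rooted subgraphs, cf.\ \cite{JOR}. Let $P_1,\dots,P_n$, $n\ge0$, be symmetric relations on $\supp f_0$ whose sections have $f_0$-measure at most $p_1/N,\dots,p_n/N$. Given $0\le g\le g_\infty$ with mean $\langle g\rangle=\int gf_0$, let $X$ be the sum of $g(z^0_{j_0})$ over all sequences of distinct indices $j_0,\dots,j_n$ with $(z^0_{j_{k-1}},z^0_{j_k})\in P_k$ for each $k$.

Condition on a bounded number of particles. The paths avoiding them contribute at most $\mu=N\langle g\rangle\prod p_k$ to the conditional mean of $X$. The other paths contribute $\lesssim\nu=g_\infty\prod\max(1,p_k)$, as one sees by integrating the free vertices one at a time, each against the edge that leads towards a fixed frozen vertex. Expanding $X^q$, we get $\mathbb EX^q\le C_q(\mu+\nu)^q$ for every $q$. Thus $X\le N^\eta(\mu+\nu)$ outside a negligible event.

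For the relations $d\le R$, $d\le u_1$ and $d\le\bar\omega$ we can take $p\le1$, $p\lesssim N^{-0.2}$ and $p\preceq N^{-0.376}$, respectively. Two linked characteristics stay within $2\bar\omega$ for a time at least $\bar\omega/(2Mu_2)$, with relative speed at most $2Mu_2$. Since $\Phi_t$ preserves volume, Fubini's theorem gives $p\preceq N\omega u_2^3=N^{0.156}$ for links.

Every element of $A$ starts a path of $R$-edges ending with an $\bar\omega$-edge. Every element of $B$ starts a path of $R$-edges that either ends with a $u_1$-edge, or contains one link and ends with an $\bar\omega$-edge. By (a) these paths have bounded length. Hence
\begin{equation}\label{eq:three}
\begin{gathered}
\sum_jg(z_j^0)\preceq N\langle g\rangle+g_\infty,\qquad
\sum_{j\in A}g(z_j^0)\preceq N^{0.624}\langle g\rangle+g_\infty,\\
\sum_{j\in B}g(z_j^0)\preceq N^{0.8}\langle g\rangle+N^{0.156}g_\infty.
\end{gathered}
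\end{equation}
By conditioning on $z_i^0$, we may let $g$ depend on $z_i^0$, provided that $i$ is regular in the third bound. Indeed the relevant paths then avoid $i$, except for those starting in the component of $i$, which account for at most $150$ terms.

\smallskip\noindent\emph{Choice of the weights.} Indicator functions give the rest of (b). Next, \eqref{eq:abs} applies to any two characteristics with $d\ge\omega$, and gives $w_\tau\preceq1/d$ for $\tau\in\{\kappa,\omega\}$. Changing variables by $\Phi_t$ and using \eqref{eq:sep}, we also have
$$
\langle w_\tau\rangle+\langle d^{-1}w_\tau\one_{d\ge\omega}\rangle\preceq\tau,\qquad \langle w_\tau\one_{d\le N^{-1/8}}\rangle\preceq\tau N^{-1/4}.
$$
Now (c) follows from \eqref{eq:three}, since $d_{ij}>R$ when $i\notin A$ and $j\in A$.

In (d) we always have $d_{ij}>R$. The first sum is $\preceq N^{0.624}\omega+R^{-1}+\Lambda\omega u_2^{-2}\lesssim N^{0.301}$. In the second sum, the first bound in \eqref{eq:three} shows that the terms containing $\beta_0$ give $\preceq\Lambda\beta_0(N\kappa+R^{-2})\lesssim N^{0.298}$, and that the remaining terms with $d_{ij}\le N^{-1/8}$ give $\preceq N^{1/4}+R^{-1}$. By the third bound, the rest is $\preceq N^{0.3}+N^{0.281}$.

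Finally, $\theta_r\lesssim L$ and $f_0\theta_r\lesssim L\osc_rf_0$, as one checks by distinguishing whether or not $\inf_{B(z,r)}f_0\ge f_0(z)/2$. So $\langle\theta_r\rangle\lesssim Lr$ by \eqref{eq:H}, and (e) follows from \eqref{eq:three}.
\end{proof}

By (b), if the configuration is typical and all trajectories are tame, then
\begin{equation}\label{eq:mult}
\#\{j:|x_j(t)-x|\le N^{-1/2}\}\preceq1\qquad\text{for all }t\text{ and }x.
\end{equation}

\section{Stability estimates}\label{sec:stab}

In this section the initial configuration is typical. We measure the depth of a configuration $Z=(z_1,\dots,z_N)$ by
$$
D_{ij}=\log^+\frac{r_*}{|x_i-x_j|},\qquad D_i=\max_{j\ne i}D_{ij},\qquad \cD(Z)=\sum_{i\ge2}\max_{j<i}D_{ij}.
$$
Initially $\cD=0$. Let $T_*$ be the minimum of $T$ and the first time at which $\cD=\Lambda$ along \eqref{eq:newton}. The solution exists on $[0,T_*]$, and all distances are at least $r_*e^{-\Lambda}$ there.

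\subsection{Deep encounters}
We write $K=K_{r_*}+k$. The kernel $k$ is odd and vanishes for $|y|\ge r_*$. It satisfies $|k(y)|\le1/|y|$ and $|k(y)-k(\tilde y)|\lesssim|y-\tilde y|/\min(|y|,|\tilde y|)^2$. Also, $k=\nabla P$ with $P$ radial and $|P(y)|\le\log^+(r_*/|y|)$.

In the next two lemmas we fix $t\le T_*$ and assume that the solution of \eqref{eq:newton} is tame on $[0,t]$. We set $y_{ij}=x_i-x_j$. A \emph{visit} to $i$ is a pair $(j,J)$, with $j$ separated from $i$, such that $|y_{ij}|<r_*$ somewhere in $J\cap[0,t]$. We denote its speed by $u$. Estimating $k$ in absolute value would cost $\Lambda/(Nu)$ per visit, and we need to remove the factor $\Lambda$.

\begin{lemma}\label{lem:deep}
For $i\notin A$,
$$
\Big|\frac1N\sum_{j\ne i}\int_0^tk(y_{ij})\,ds\Big|\lesssim\sum_{\text{\rm visits}}\frac1{Nu}+\mathcal R_i,\qquad \mathcal R_i\preceq\beta_0+\frac{D_i(t)}{N\omega}.
$$
If $i$ is regular, one can take $\mathcal R_i\preceq N^{-0.699}+D_i(t)/(Nu_1)$.
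\end{lemma}

\begin{proof}
Consider the Zygmund seminorms
$$
\beta_i=\sup\frac{|x_i(s+h)+x_i(s-h)-2x_i(s)|}h,
$$
where the supremum is over $0<h\le N^{-18}$ and $[s-h,s+h]\subset[0,t]$. By tameness, $\beta_i\preceq\omega$ for all $i$.

\smallskip\noindent\emph{One encounter.} Let $i,j$ be separated and meet in $J$, and let $[s_1,s_2]\subset J^+\cap[0,t]$ have length at most $2N^{-18}$. Let $t_*$ minimize $|y|=|y_{ij}|$ on this interval, and set $b=|y(t_*)|$. By oddness and \eqref{eq:line},
$$
|k(y(t_*+s))+k(y(t_*-s))|\lesssim\frac{b+(\beta_i+\beta_j)s}{(b+us)^2}.
$$
We use this on the largest subinterval centered at $t_*$, and we use $|k|\le\one_{|y|<r_*}/|y|$ on the remainder. As $b\ge r_*e^{-\Lambda}$, we obtain
\begin{equation}\label{eq:one}
\Big|\int_{s_1}^{s_2}k(y)\,ds\Big|\lesssim\frac1u\Big(1+\frac{\Lambda(\beta_i+\beta_j)}u+|D_{ij}(s_2)-D_{ij}(s_1)|\Big).
\end{equation}

\smallskip\noindent\emph{The seminorms.} Let $i\notin A$. The second difference of $x_i$ equals $\int_0^h(v_i(s+r)-v_i(s-r))\,dr$. The particles that stay at distance at least $1/N$ from $x_i$ on $[s-h,s+h]$ contribute $O(N^{-17})$ to $\beta_i$. By \eqref{eq:mult}, the number of the other particles is $\preceq1$. For each of them we use \eqref{eq:abs} for $K_{r_*}$ and \eqref{eq:one} for $k$. The last term in \eqref{eq:one} has bounded average, because by \eqref{eq:line}, for some $c\in\R$,
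$$
\frac1h\int_0^h|D_{ij}(s+r)-D_{ij}(s-r)|\,dr\lesssim1+\frac1h\int_0^h\Big|\log\frac{|r-c|}{|r+c|}\Big|\,dr\lesssim1.
$$
Therefore
$$
\beta_i\preceq N^{-17}+\max_j\Big(\frac1{Nd_{ij}}+\frac{\Lambda(\beta_i+\beta_j)}{Nd_{ij}^2}\Big),
$$
where $j$ ranges over the particles that come within $1/N$ of $i$.

Let $\beta$ be the maximum of $\beta_i$ outside $A$, and $\beta'$ its maximum outside $B$. If $i$ is regular and $j\in A$ comes within $1/N$ of it, then $d_{ij}>u_2$, since they are not linked. The definition of the classes thus yields
$$
\beta\preceq\frac1{N\omega}+\frac{\Lambda\beta}{N\omega^2}+\frac{\Lambda\omega}{NR^2},\qquad
\beta'\preceq\frac1{Nu_1}+\frac{\Lambda\beta'}{Nu_1^2}+\frac{\Lambda\beta}{NR^2}+\frac{\Lambda\omega}{Nu_2^2}.
$$
In both inequalities the second term can be absorbed, by \eqref{eq:num}. Hence $\beta\preceq\beta_0$ and $\beta'\preceq N^{-0.699}$.

\smallskip\noindent\emph{Summation.} By \eqref{eq:line}, the set $\{|y_{ij}|<r_*\}$ is covered by disjoint intervals of length at most $N^{-19}$, no more than one for each visit. We may choose them so that $D_{ij}$ vanishes at their endpoints, except possibly at $t$. We apply \eqref{eq:one} to each interval. By \eqref{eq:mult}, the endpoint $t$ gives the stated terms in $D_i(t)$.

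It remains to sum the terms $\Lambda(\beta_i+\beta_j)/(Nu^2)$. For a visit, $u^{-2}\preceq w_{ij}/d_{ij}$ by Lemma~\ref{lem:pair}(ii). So Lemma~\ref{lem:typ}(c) shows that their sum is $\preceq\frac\Lambda N(\beta_0\omega^{-2}+\omega R^{-2})\le2\beta_0$. If $i$ is regular, the partners in $B$ give $\preceq N^{-0.699}$ by Lemma~\ref{lem:typ}(d). For regular partners $\Lambda\beta'/u\le1$, so their contribution is included in the sum over visits.
\end{proof}

Inside a group, the particles can be deflected through large angles or form tight binaries. As in \cite{HL1}, we keep their mutual forces exactly, and we will control them through the energy of the group. For each group $G$ we fix one member and call $\hat z_G$ its characteristic. We set $\hat z_i=\hat z_G$ for $i\in G$. By \eqref{eq:sep} we have $|\hat z_i-\bar z_i|\le2M\ell_i$, and $\hat z_i$ is a tame trajectory of $i$.

\begin{lemma}\label{lem:work}
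Let $G\subset A$ be a group, let $p_i=v_i-\hat v_G$, and let $W_J$ be the maximum of $|p_i|$ over $i\in G$ and $J^+\cap[0,t]$. Then
$$
\Big|\frac1N\sum_{i\in G}\sum_{j\notin G}\int_0^tp_i\cdot k(y_{ij})\,ds\Big|\lesssim\sum_{i\in G}\ \sum_{\text{\rm visits to }i}\frac{W_J}{Nu}+o(\omega^2).
$$
\end{lemma}

\begin{proof}
Fix $j\notin G$. The times at which $\min_{i\in G}|y_{ij}|<r_*$ are covered by $O(L)$ disjoint intervals $I$ of length $\lesssim N^{-19}$. All the $P(y_{ij})$ vanish at their endpoints, except possibly at $t$. On one such interval, write the initial value of $\hat v_G-\bar v_j$ as $ue$ with $|e|=1$. This $u$ is comparable to the speeds of the corresponding visits, and $y_{ij}'=ue+O(\bar\omega)$ on $I$.

The component of $y_{ij}$ orthogonal to $e$ is at most $|y_{ij}(t_*)|+C\bar\omega|s-t_*|$. By \eqref{eq:line}, the orthogonal component of $k(y_{ij})$ thus has $L^1(I)$ norm $\lesssim1/u+\bar\omega\Lambda/u^2$. For the parallel component,
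$$
e\cdot k(y_{ij})=\frac1u\frac d{ds}P(y_{ij})+O\Big(\frac{\bar\omega}u|k(y_{ij})|\Big).
$$
Recall that $|p_i|\preceq\omega$. Up to the terms $W_J/(Nu)$ and an error $\preceq\omega^2\Lambda/(Nu^2)$, the contribution of $I$ is therefore
\begin{equation}\label{eq:parts}
\frac1{Nu}\Big[\sum_{i\in G}(p_i\cdot e)P(y_{ij})\Big]_{\partial I}-\frac1{Nu}\int_I\sum_{i\in G}(\dot p_i\cdot e)P(y_{ij})\,ds.
\end{equation}
By \eqref{eq:mult}, the boundary terms of all the intervals add up to $\preceq\Lambda/N$, which is $o(\omega^2)$.

For the forces internal to $G$ we symmetrize, as in \cite{Sch}. Since
$$
|P(y_{ij})-P(y_{i'j})|\,|K(x_i-x_{i'})|\le\frac{\one_{|y_{ij}|<r_*}}{|y_{ij}|}+\frac{\one_{|y_{i'j}|<r_*}}{|y_{i'j}|},
$$
they contribute $\lesssim\Lambda/(N^2u^2)\le\omega^2\Lambda/(Nu^2)$ to \eqref{eq:parts}.

The field $E$, and the particles that stay at distance at least $1/N$ from $G$ during $I$, contribute $O(N^{-17})$. Let $d_l=\min_{i\in G}d_{il}$. By \eqref{eq:abs}, any other particle $l\notin G$ contributes
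$$
\preceq\frac{\Lambda^2}{N^2d_jd_l}\le\frac{\omega^2\Lambda}N\big(d_j^{-2}+d_l^{-2}\big).
$$
For a given $(j,I)$, the number of such $l$ is $\preceq1$ by \eqref{eq:mult}. Conversely, a given $l$ is within $1/N$ of $G$ only during $O(L)$ intervals of length $\preceq1/(N\omega)\ll N^{-1/2}$. Using \eqref{eq:mult} again, it occurs for $\preceq1$ pairs $(j,I)$.

Summing over the particles $j$ that come within $1/N$ of $G$, and using Lemmas~\ref{lem:pair}(ii) and~\ref{lem:typ}(c), we conclude that the total error is
$$
\preceq\frac{\omega^2\Lambda}N\sum_jd_j^{-2}\preceq\frac{\omega^2\Lambda}{N}\,\omega^{-2}=N^{-0.001}\omega^2.\qedhere
$$
\end{proof}

\subsection{Comparison with the characteristics}
Given a set $S$ of indices, a \emph{regularized motion with passive set $S$} is a solution of
\begin{equation}\label{eq:reg}
\dot x_i=v_i,\qquad\dot v_i=\frac1N\sum_{j\notin S}K_\e(x_i-x_j),\qquad 1\le i\le N.
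\end{equation}

\begin{prop}\label{prop:coarse}
\emph{(i)} On $[0,T_*]$ the solution of \eqref{eq:newton} is tame, and
$$
|x_i-\bar x_i|\le N^{o(1)}\tau_i,\qquad |v_i-\bar v_i|\le N^{o(1)}\tau_i+N^{C\eta}\frac{D_i}{N\omega}.
$$
\emph{(ii)} Consider a regularized motion whose passive set consists of at most $2L^2$ regular particles. If $|z_i-\bar z_i|\le N^{o(1)}\tau_i$ for all $i$ at some time $t_0$, then a bound of the same form holds on $[0,T]$. In particular, the motion is tame.
\end{prop}

\begin{proof}
In case (i) we let $t_0=0$, $S=\emptyset$ and $a=r_*$. In case (ii) we let $a=\e$, and the terms involving $k$ are absent. Choose $m=N^{o(1)}$, $m\ge 1$, such that $|z_i-\hat z_i|\le m\tau_i$ at $t_0$, and define
$$
\tau_i(t)=4m\tau_ie^{\lambda|t-t_0|},\qquad\lambda=C_1\sqrt L,
$$
with $C_1$ large. Suppose that, between $t_0$ and $t$,
\begin{equation}\label{eq:boot}
|x_i-\hat x_i|\le\tau_i(\cdot)\ \text{ for all }i,\qquad
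|v_i-\hat v_i|\le\begin{cases}\lambda\tau_i(\cdot)/2&\text{for }i\in A,\\ \omega&\text{for }i\notin A.\end{cases}
\end{equation}
As $e^{\lambda T}=N^{o(1)}$, the motion is tame on this interval. By continuity, it suffices to improve \eqref{eq:boot} strictly at time $t$.

By Lemma~\ref{lem:typ}(b), the acceleration of $\hat x_i$ is $\frac1N\sum_jK_\kappa(\hat x_i-\bar x_j)+O(\kappa)$. We may omit from this sum the members of the group of $i$. We compare the remaining terms with $K_a(x_i-x_j)$.

The partners $j\in A$ give a total impulse $\preceq1/(N\omega)$, by Lemmas~\ref{lem:pair}(ii) and~\ref{lem:typ}(c). The same holds for the missing terms $j\in S$, by \eqref{eq:abs}. To the other partners we apply Lemma~\ref{lem:pair}(i) and \eqref{eq:sum}, taking for $\tau$ the maximum of $\tau_i(\cdot)$ on the window. Since $\lambda|J|\le1$, they give
\begin{equation}\label{eq:gron}
\lesssim\sum_JL\,|J|\max_J\tau_i(\cdot)\lesssim\frac L\lambda\,\tau_i(t),
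\end{equation}
where $J$ runs over the windows between $t_0$ and $t$. By Lemma~\ref{lem:pair}, the same bounds hold for $\sum_{\text{visits}}1/(Nu)$.

Let $i\notin A$. Since $\beta_0+1/(N\omega)\le N^{-0.02}\kappa$, Lemma~\ref{lem:deep} yields
\begin{equation}\label{eq:vel}
|v_i-\bar v_i|(t)\le m\kappa+\frac{CL}\lambda\tau_i(t)+N^{C\eta}\frac{D_i(t)}{N\omega},
\end{equation}
with no last term in case (ii). This is $o(\omega)$ by \eqref{eq:num}. By \eqref{eq:line}, each visit contributes $\lesssim r_*/u$ to $\int D_i\,ds$, so the last term has negligible integral. Therefore
$$
|x_i-\bar x_i|(t)\le\Big(\frac14+\frac{CL}{\lambda^2}+o(1)\Big)\tau_i(t)<\tau_i(t)
$$
if $C_1$ is large.

Now let $G\subset A$ be a group. The sum of $\frac12\sum_{i\in G}|v_i-\hat v_G|^2$ and the internal potential energy of $G$ changes only through the work of the external forces and of $-E(\hat x_G)$. The potential energy is $O(\Lambda/N)=o(\omega^2)$, for either sign of $\sigma$. On each window, the work is bounded by $\lambda\max_J\tau_i(\cdot)$ times the impulses estimated above, except for the part due to $k$, which is covered by Lemma~\ref{lem:work}. Hence, for $i\in G$,
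$$
|v_i-\hat v_G|^2(t)\lesssim m^2\ell_G^2+L\,\tau_i(t)^2+o(\omega^2)\lesssim L\,\tau_i(t)^2,
$$
with a constant independent of $C_1$. This improves the velocity bound if $C_1$ is large. Integrating the velocity bound in \eqref{eq:boot} gives $|x_i-\hat x_i|(t)\le\frac34\tau_i(t)$.
\end{proof}

\subsection{Comparison with a regularized system}
Let $Z^\e$ solve \eqref{eq:reg} with $S=\emptyset$ and initial data $(z_i^0)$. It is tame by Proposition~\ref{prop:coarse}. We need to count its encounters down to the scale $\e\ll\kappa$, where the characteristics give no information. Consider the inequalities
\begin{equation}\label{eq:count}
\sum_{j\ne i,\ j\text{ regular}}\int_{J\cap[0,t]}\one_{|x_i^\e-x_j^\e|\le r}\,ds\le C_0Nr^2|J|
\end{equation}
for all regular $i$, all windows $J$, and all $r=2^n\e\le1$, $n\ge0$.

\begin{lemma}\label{lem:count}
If $C_0$ is large, the probability that the configuration is typical and \eqref{eq:count} fails at $t=T$ is $O(N^{-2})$.
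\end{lemma}

\begin{proof}
On this event, let $t_1$ be the first time at which equality holds, say for $(i,J,r)$. Set $q=\lceil L^2\rceil$. For a set $S\not\ni i$ of $q$ indices, let $Z^S$ solve \eqref{eq:reg} with initial data $(z_j^0)$.

We claim that, if $S$ consists of regular particles, then $|x_j^S-x_j^\e|\le\e$ on $[0,t_1]$ for every regular $j$. Indeed, $Z^S$ is tame by Proposition~\ref{prop:coarse}. In the difference of the velocities of a regular particle, the partners in $B$ contribute $\preceq N^{-0.699}$, by Lemmas~\ref{lem:pair}(ii) and~\ref{lem:typ}(d). Those in $S$ contribute $\preceq1/(Nu_1)=N^{-0.7}$, by \eqref{eq:abs}. Suppose that the position errors of the regular particles are at most $\tau(s)=N^{-0.695}e^{\lambda s}\le\e$ up to a time $t\le t_1$. For $|y-\hat y|\le2\e$ we have
$$
|K_\e(y)-K_\e(\hat y)|\lesssim\frac{|y-\hat y|}{|\hat y|^2+\e^2}.
$$
So, by \eqref{eq:count}, the remaining partners contribute $\lesssim C_0L\tau(t)/\lambda$. If $\lambda$ is a large multiple of $\sqrt{C_0L}$, integrating in time improves the assumed bound. This proves the claim.

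Let $X_j$ be the summands in \eqref{eq:count} at time $t_1$, and let $\Sigma=C_0Nr^2|J|$ be their sum. By \eqref{eq:abs}, $X_j\preceq r/u_1$. Since $N\e u_1=N^{0.01}$, we have $q\max_jX_j\le\Sigma/2$. Hence the sum of $X_{j_1}\cdots X_{j_q}$ over distinct regular indices is at least $(\Sigma/2)^q$. By the claim, for $j\in S=\{j_1,\dots,j_q\}$,
$$
X_j\le Y_j^S:=\int_J\one_{|x_i^S-x_j^S|\le3r}\,\one_{|v_j^S|\le V}\,ds,
$$
where $V-1$ bounds the speeds on the support of $f$.

The variables $Y_j^S$ are defined for all initial data. Fix $i,J,r,S$ and condition on the data outside $S$. Then $x_i^S$ is determined, and the particles of $S$ move independently in a given Lipschitz field. By Liouville's theorem their phase-space densities are at most $\|f_0\|_\infty$. Thus $\mathbb E\prod_{j\in S}Y_j^S\le(C_2r^2|J|)^q$, with $C_2$ independent of $C_0$. By Markov's inequality, a given triple $(i,J,r)$ occurs with probability at most $(2C_2/C_0)^q$. We take $C_0=6C_2$ and sum over the $O(NL^2)$ triples.
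\end{proof}

\begin{prop}\label{prop:fine}
Assume that \eqref{eq:count} holds at $t=T$.

\emph{(i)} On $[0,T_*]$, for every regular $i$, the solution of \eqref{eq:newton} satisfies
$$
|x_i-x_i^\e|\le N^{o(1)}\e,\qquad|v_i-v_i^\e|\le N^{o(1)}\e+N^{C\eta}\frac{D_i}{Nu_1}.
$$
\emph{(ii)} Consider a motion as in Proposition~\ref{prop:coarse}\emph{(ii)}, with $S=\emptyset$. If $|z_i-z_i^\e|\le N^{o(1)}\e$ at time $t_0$ for all regular $i$, then a bound of the same form holds on $[0,T]$.
\end{prop}

\begin{proof}
The motions are tame by Proposition~\ref{prop:coarse}. Let $m\e$ bound the errors of the regular particles at $t_0$, with $1\le m=N^{o(1)}$. Suppose that their position errors are at most $\tau(s)=4m\e e^{\lambda|s-t_0|}$ between $t_0$ and $t$.

In the difference $v_i-v_i^\e$, the partners in $B$ contribute $\preceq N^{-0.699}$, by Lemmas~\ref{lem:pair}(ii) and~\ref{lem:typ}(d). For regular partners we use Lemma~\ref{lem:pair}(i) with $\hat y=x_i^\e-x_j^\e$. Thanks to \eqref{eq:count} we can apply \eqref{eq:sum}, and as in \eqref{eq:gron} they contribute $\lesssim L\tau(t)/\lambda$. Both bounds include the sums over visits. By Lemma~\ref{lem:deep},
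$$
|v_i-v_i^\e|(t)\le m\e+\frac{CL}\lambda\tau(t)+N^{C\eta}\frac{D_i(t)}{Nu_1},
$$
with no last term in case (ii). We conclude as after \eqref{eq:vel}, taking for $\lambda$ a large multiple of $\sqrt L$.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

We begin by deducing the corollary from the theorem.

\begin{proof}[Proof of Corollary~\ref{cor}]
Let $\bar\mu_N(t)$ be the empirical measure of the characteristics. These are independent with law $f_t$, so $\mathbb EW_1(\bar\mu_N(t),f_t)\lesssim N^{-1/4}$ by \cite[Theorem 1]{FG}. This distance changes by $O(1/N)$ when one particle is changed, and it is Lipschitz in $t$. McDiarmid's inequality on a time grid of mesh $1/N$ then gives $\sup_tW_1(\bar\mu_N(t),f_t)\lesssim N^{-1/4}$, outside an event of probability $\lesssim Ne^{-c\sqrt N}$. Finally, $W_1(\mu_N(t),\bar\mu_N(t))\le N^{-1/3}$ on the event of Theorem~\ref{thm:main}.
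\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
We take $\eta<\zeta/3$. For a typical configuration, Proposition~\ref{prop:coarse}(i) gives both estimates on $[0,T_*]$. Indeed $\bar\omega\le N^{-1/3}$, $\kappa^2=N^{-1+2\eta}$, and $|A|\bar\omega^2/N\preceq N^{-1.064}$.

Let $\mathcal E$ be the event that the configuration is typical, that \eqref{eq:count} holds at $t=T$, and that $\cD(Z(T_*))=\Lambda$. By Lemmas~\ref{lem:typ} and~\ref{lem:count}, it remains to prove that $\mathbb P(\mathcal E)=O(N^{-2})$.

\medskip\noindent\textbf{Step 1: reduction to a fixed time.} Consider a time grid of mesh $r_*e^{-\Lambda}N^{-2}$. On $\mathcal E$, let $t$ be the last grid point not exceeding $T_*$. As the speeds are bounded, each distance at time $t$ is at most $1+1/N$ times its value at $T_*$. Hence
\begin{equation}\label{eq:depth}
\Lambda-1\le\cD(Z(t))\le\Lambda.
\end{equation}

\medskip\noindent\textbf{Step 2: correction of a few velocities.} At time $t$, at most $10\Lambda/L^2$ particles have $D_i\ge L^2$. To see this, let $r=r_*e^{-L^2}$. By \eqref{eq:depth}, at most $\Lambda/L^2$ particles lie within $r$ of a particle of smaller index. The other particles with $D_i\ge L^2$ are at mutual distances larger than $r$, and each lies within $r$ of one of the former. A disc of radius $r$ contains at most nine of them.

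For these particles we add to $v_i(t)$ a vector $s_i\in N^{-2}\mathbb Z^2$, $|s_i|\le1$, such that $|v_i(t)+s_i-v_i^\e(t)|\le N^{-2}$. We set $s_i=0$ for the others, and regard $s$ as a translation of $\R^{4N}$. The number of possible $s$ is $e^{O(\Lambda/L)}$. We have thus split $\mathcal E$ into at most $e^{\Lambda+o(\Lambda)}$ events $\mathcal E_{t,s}$.

\medskip\noindent\textbf{Step 3: the backward flow.} Let $\Psi_t$ be the flow of \eqref{eq:reg} with $S=\emptyset$, which preserves Lebesgue measure on $\R^{4N}$. Tile $\R^{4N}$ by cubes of side $N^{-2}$. Let $Z^0\in\mathcal E_{t,s}$, and let $Y$ be any point in the cube that contains $Z(t)$.

If $D_i<L^2$, the terms containing $D_i$ in Propositions~\ref{prop:coarse}(i) and~\ref{prop:fine}(i) are $o(\kappa)$ and $o(\e)$, respectively. The other velocities were corrected in Step 2. Hence $Y+s$ satisfies the assumptions of part (ii) of both propositions, with $t_0=t$. It follows that $\Xi=(\xi_i)=\Psi_t^{-1}(Y+s)$ satisfies
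$$
|\xi_i-z_i^0|<\begin{cases}\delta&\text{if $i$ is regular},\\ N^\eta\kappa&\text{if }i\in B\setminus A,\\ \bar\omega&\text{if }i\in A.\end{cases}
$$
Let $\mathcal B$ be the $1$-neighborhood of $\supp f_0$, and define
$$
g(\xi)=\sup_{B(\xi,\delta)}f_0+\delta\one_{\mathcal B}(\xi).
$$
Then $f_0(z_i^0)\le g(\xi_i)$ for regular $i$. More generally, $f_0(z_i^0)\le e^{\theta_r(z_i^0)}g(\xi_i)$ whenever $|\xi_i-z_i^0|<r\le1$. By Lemma~\ref{lem:typ}(e),
\begin{equation}\label{eq:dom}
f_0^{\otimes N}(Z^0)\le e^{o(\Lambda)}H(Y),\qquad H(Y):=g^{\otimes N}\big(\Psi_t^{-1}(Y+s)\big).
\end{equation}
The function $H$ depends only on $t$ and $s$. By \eqref{eq:H},
\begin{equation}\label{eq:mass}
\int H\,dY\le(1+C\delta)^N=e^{o(\Lambda)}.
\end{equation}

\medskip\noindent\textbf{Step 4: the volume of deep configurations.} Let $Y$ be uniformly distributed in a cube $Q$ of the tiling. Conditionally on the particles of index smaller than $i$, the mean of $\exp(\frac32\max_{j<i}D_{ij})$ is at most
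$$
1+N\cdot N^4\int_{|x|<r_*}\Big(\frac{r_*}{|x|}\Big)^{3/2}dx\le1+\frac1N.
$$
So $e^{3\cD/2}$ has mean at most $e$ on $Q$, and $|Q\cap\{\cD\ge\Lambda-1\}|\lesssim e^{-3\Lambda/2}|Q|$.

The map $Z^0\mapsto Z(t)$ is injective and preserves volume on the open set where it is defined. We change variables, average \eqref{eq:dom} over each cube, and use \eqref{eq:depth} and \eqref{eq:mass}. This gives
$$
\mathbb P(\mathcal E_{t,s})\le e^{o(\Lambda)}\sum_Q\frac{|Q\cap\{\cD\ge\Lambda-1\}|}{|Q|}\int_QH\,dY\le e^{-3\Lambda/2+o(\Lambda)}.
$$
Summing over $t$ and $s$ we obtain $\mathbb P(\mathcal E)\le e^{-\Lambda/2+o(\Lambda)}$, and the theorem follows.\qed

\section{Summary and perspectives}

The proof compares the particles with two reference motions. The characteristics give the accuracy $N^{-1/2+o(1)}$ for most positions, and they determine which encounters are slow. The regularized system is accurate enough for a volume argument across the jumps of $f_0$. In both comparisons the effective Lipschitz constant of the force is $\log N$. Since the equations are of second order, errors grow at the rate $\sqrt{\log N}$, and this is why the exponents do not depend on $T$.

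Assumption \eqref{eq:H} is used only in Lemma~\ref{lem:typ}(e) and in \eqref{eq:mass}. Thus, for every bounded and compactly supported $f_0$, the estimates of Theorem~\ref{thm:main} hold with high probability up to the time $T_*$. We do not know how to show that $T_*=T$ in that generality.

Finally, the logarithmic form of the potential is essential, since it makes large deflections require exponentially small distances. In three dimensions they occur already at distance $1/N$, and our argument does not remove the restriction to short times in \cite{HL1,HL2}.

\end{document}
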